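\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thm}{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\E}{\mathbb{E}}

\title{The Optimal Length of Relaxed Locally Decodable Codes over Large Alphabets, and a Separation for Every Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We determine the exact length exponent of relaxed locally decodable codes (RLDCs) whose symbols have polylogarithmically many bits. For every $q\ge2$ and every constant error below $1/(q+2)$, the optimal exponent of a $q$-query RLDC is $q/(q-1)$. The lower bound covers nonlinear codes and adaptive decoders with two-sided error. For larger errors we determine the exponent up to an additive $O(1/q^2)$. At error $1/3$ and $q\ge7$, our codes are polynomially shorter than the Katz--Trevisan bound. Over these alphabets, this answers a question of Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan (STOC 2004).

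We also improve the Katz--Trevisan bound for linear (non-relaxed) locally decodable codes with long symbols: with $k^{o(1)}$-bit symbols, the exponent is at least $(q-1)/(q-2)$. Hence, among linear codes, relaxation saves a polynomial factor for \emph{every} $q\ge2$. The proof combines random shortening with a polynomial method for edge-colored graphs of subspaces.
\end{abstract}
\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}
A locally decodable code (LDC) lets one read any message bit from a few symbols of a corrupted codeword. In a \emph{relaxed} locally decodable code (RLDC), the decoder may give up when the word is corrupted, as long as it rarely returns a wrong bit.

More precisely, let $C\colon\{0,1\}^k\to\Sigma^n$, where $\Sigma=\{0,1\}^\ell$. A relaxed decoder receives an index $i$ and reads $q$ symbols of a word $w$. If $w=C(x)$, it must output $x_i$ with probability at least $\alpha$. If $w$ is close to $C(x)$, it must output $x_i$ or $\bot$ with probability at least $\beta$. When $\alpha=\beta=1-s$ we say that it has \emph{error} $s$.

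Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan~\cite{BGHSV06} defined RLDCs, and their construction has length $k^{1+O(1/q)}$. They asked whether the length can go below $k^{q/(q-1)}$, the lower bound of Katz and Trevisan~\cite{KT00} for LDCs, since this would prove that the relaxation helps. Two questions are involved: how short can an RLDC be, and is it shorter than every LDC?

Both have seen recent progress. Goldberg, Gur, and Saraogi~\cite{GGS26a,GGS26b} proved that every binary RLDC has length $k^{1+\Omega(1/q)}$, which leaves the constant in the exponent open. Gur, Minzer, Weissenberg, and Zheng~\cite{GMWZ25} separated RLDCs from LDCs for $q=3$, using a code of length $\widetilde O(k^2)$ over a large constant alphabet. To our knowledge, the optimal exponent was not known for any $q\ge 3$, and no separation in length was known for any $q>3$ (see~\cite{CLM26}).

We answer the first question for symbols of polylogarithmic length.

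\begin{thm}\label{thm:exact}
Fix $q\ge2$ and $0<s<1/(q+2)$.
\begin{enumerate}
\item For every $0<\varepsilon<1$ and all large $k$, there is a linear $q$-query RLDC with error $s$, decoding radius $s/2$, symbols of $(\log k)^{O(1/\varepsilon)}$ bits, and length
\[ n\le k^{\frac q{q-1}+\varepsilon}\;. \]
Its decoder is non-adaptive and has perfect completeness.
\item Every $q$-query RLDC with error $s$, constant decoding radius, and $\ell$-bit symbols has length
\[ n=\Omega\left(\left(\frac{k}{\ell(\ell+\log k)}\right)^{\frac q{q-1}}\right)\;. \]
\end{enumerate}
\end{thm}

Thus the optimal exponents for $2$, $3$ and $4$ queries are $2$, $3/2$ and $4/3$. Allowing symbols of $k^{o(1)}$ bits does not lower them. Measuring the length in bits does not raise them.

When the error is larger, the exponent drops. The following theorem describes by how much.

\begin{thm}\label{thm:general}
Fix $q\ge2$, $\alpha\le1$ and $\beta<1$ with $\alpha+\beta>1$, and let $\lambda=\frac{\alpha}{\alpha+\beta-1}$. Let $e$ be the infimum of the length exponents of $q$-query RLDCs with these parameters, constant decoding radius, and polylogarithmic symbol length. Then
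\[
1+\frac1{\lfloor\lambda q\rfloor-1}\;\le\;e\;\le\;1+\frac1{\max\{q-1,\ \lceil\lambda(q-2)\rceil-1\}}\;.
\]
In particular, $e=1+\frac1{\lambda q}+O_{\lambda}(1/q^2)$.
\end{thm}

The same constant $\lambda$ appears in the lower bound of~\cite{GGS26b}. Theorem~\ref{thm:general} shows that over large alphabets it is the truth. With perfect completeness and $\beta=2/3$, the upper bound is at most $1+1/q$ for every $q\ge7$. This is below the Katz--Trevisan exponent, which applies to all LDCs with $k^{o(1)}$-bit symbols, including nonlinear and adaptive ones~\cite{KT00,DJKLR02}. So for these alphabets the question of~\cite{BGHSV06} has a positive answer.

For small error, Theorem~\ref{thm:exact} shows that no RLDC beats the Katz--Trevisan exponent, so a separation needs a better bound for LDCs. The known improvements lose a factor exponential in $\ell$, and give nothing for symbols as long as ours. For linear codes we prove a bound that survives.

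\begin{thm}\label{thm:ldc}
Fix $q\ge3$. Every linear $q$-query LDC with constant decoding radius and $k^{o(1)}$-bit symbols has length
\[ n\ge k^{\frac{q-1}{q-2}-o(1)}\;. \]
For $q=2$, the length is $k^{\omega(1)}$.
\end{thm}

Since $\frac{q-1}{q-2}>\frac q{q-1}$, linear RLDCs are polynomially shorter than linear LDCs for every $q\ge2$ and every constant error. See Theorem~\ref{thm:ldc-full} for a quantitative statement.

\paragraph{What remains open.}
Our lower bounds apply to every alphabet, but the matching construction needs symbols of polylogarithmic length. We do not determine the exponent of binary RLDCs. Theorem~\ref{thm:ldc} is proved only for linear codes.

\subsection{Edge-Colored Graphs of Subspaces}
The main tool behind Theorem~\ref{thm:ldc} is an extremal statement in linear algebra.

\begin{lemma}\label{lem:graph}
Let $V_1,\dots,V_n$ be subspaces of dimension at most $\ell$ of a finite vector space over $\F_2$, and let $(e_i)_{i\in I}$ be linearly independent vectors. Let $G$ be a loopless multigraph on $[n]$ whose edges are colored by $I$, so that every color class is a matching. Suppose that $e_i\in V_u+V_v$ for every edge $\{u,v\}$ of color $i$. Then, for every integer $t\ge1$, the number of edges of $G$ is at most
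\[ 24\,t^2(\ell+1)^{t+1}\,n^{1+1/t}\;. \]
\end{lemma}

For $\ell=1$, the edge-isoperimetric inequality on the hypercube gives $O(n\log n)$ edges~\cite{GKST06}. Reducing to this case, by keeping one vector from each subspace, costs a factor exponential in $\ell$. In Lemma~\ref{lem:graph} the cost is polynomial in $\ell$ for each fixed $t$.

\subsection{Related Work}
Our construction follows the plan of~\cite{BGHSV06}, which verifies a bit through a chain of nested blocks. The chain is realized by a random walk in a Reed--Muller code, an idea of Chiesa, Gur, and Shinkar~\cite{CGS22} that was refined by Asadi and Shinkar~\cite{AS21}. Storing restrictions to lines as symbols is standard in low-degree testing~\cite{RS96}. The point of our version is that each link of the chain costs exactly one query.

Lower bounds for RLDCs go through sample-based decoding~\cite{GL21,DGL23,GGS26a,GGS26b}. We use the decoder and the capped Horvitz--Thompson estimator of~\cite{GGS26b} with almost no change. Our contribution to this part is a sharp form of the spreadness extraction lemma of~\cite{GGS26a}. Under the hypothesis of Theorem~\ref{thm:exact}, it raises the exponent from about $1+1/(\lambda q)$ to $1+1/(q-1)$.

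Binary LDCs have length $\widetilde\Omega(k^{q/(q-2)})$~\cite{KdW04,AGKM23,BHKL25,JM25}. The dependence on the symbol length is studied in~\cite{GKST06,WdW05}. Reducing the number of queries of a linear LDC by a random restriction is an idea of Woodruff~\cite{Woo07,Woo12}; see also~\cite{DS07}. Finite-degree closures, which we use in proving Lemma~\ref{lem:graph}, are studied by Nie and Wang~\cite{NW15}.

Relaxation is known \emph{not} to help for binary codes with two queries~\cite{BBC23}, or, under further assumptions on the decoder, when the soundness error is below $|\Sigma|^{-q}$~\cite{GKMM25,CLM26}. Our codes lie outside both regimes.

\section{Proof Overview}
\subsection{One Query per Level}
Encode the message as a low-degree polynomial $P$ on $\F^m$, and split the $m$ variables into $L$ equal groups. The codeword lists the restriction of $P$ to every line whose direction is supported on a single group. There are about $k$ points and $k^{1/L}$ directions, so the length is about $k^{1+1/L}$.

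The decoder starts at the point that holds $x_i$. It moves along a random line in the first group, then along a random line in the second group, and so on. After $L$ moves it is at a uniform point, and it reads one more line there. This last symbol is uniformly located, so it is probably correct. If the first symbol is wrong, then somewhere along the walk a wrong line is followed by a correct one, and the two almost surely disagree where they meet. So $q=L+1$ queries suffice.

If the decoder only needs to catch an error with probability $1/\lambda$, it can check a random $1/\lambda$ fraction of the walk. This allows $L\approx\lambda q$.

\subsection{Why the Levels Cannot Be Wider}
The walk suggests the shape of a general decoder. Its $j$-th query is spread over about $n^{j/q}$ positions, for $j=1,\dots,q$. We show that any wider spacing leaves a gap.

Sort the positions into levels according to how often they are queried. A level $j$ is a \emph{cut} of a query set if, for every $t$, fewer than $t$ of its queries lie in the next $t$ levels. Given a cut, one can guess the symbols up to level $j$ and capture the remaining queries by sampling. A ballot-type count shows that $q$ queries spread over $d+1$ levels have at least $d+1-q$ cuts. The important feature is that this is positive already for $d=q$.

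\subsection{The Challenge of Long Symbols}
For a linear LDC, the symbols are subspaces $V_u\subseteq\F_2^k$. We pass to the quotient by about $k/\ell$ random symbols. Decoding sets that had all but two of their elements sampled become edges of a graph as in Lemma~\ref{lem:graph}.

The difficulty is that the edges at a vertex $u$ use different vectors of $V_u$. Consecutive edges of a path therefore do not fit together, and there is no map into a hypercube.

Low-degree polynomials restore the fit. Hash the colors into $g$ classes, and project so that each $e_i$ becomes the basis vector of its class. Let $P$ be a polynomial of degree $t$ that vanishes on all the projected subspaces. Its derivative $\partial_jP$ vanishes at the vectors used by edges of class $j$. On each $V_u$ there are only $(\ell+1)^t$ independent polynomials of degree $t$, and class $j$ is a random sample of the edges. So $\partial_jP$ also vanishes at the vectors used by almost all \emph{other} edges, and we can differentiate again.

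After $t$ steps we learn that a typical top coefficient of $P$ is zero. But vanishing on the subspaces imposes only $n(\ell+1)^t$ linear conditions, while there are $\binom gt$ top coefficients. For suitable $g$ this is a contradiction.

\section{Preliminaries}
Logarithms are in base $2$. Throughout, $\Sigma=\{0,1\}^\ell$ with $\ell\ge1$, and a code is \emph{linear} if it is linear over $\F_2$. Two words of $\Sigma^n$ are \emph{$\delta$-close} if they differ in at most $\delta n$ symbols. A \emph{$p$-random} subset of $[n]$ contains each element independently with probability $p$.

\subsection{Locally Decodable Codes}
\begin{definition}
A code $C\colon\{0,1\}^k\to\Sigma^n$ is a \emph{$(q,\delta,\alpha,\beta)$-RLDC} if there is a randomized algorithm that is given $i\in[k]$, makes at most $q$ adaptive queries to a word $w\in\Sigma^n$, and satisfies the following for every $x$ and $i$.
\begin{enumerate}
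\item If $w=C(x)$, it outputs $x_i$ with probability at least $\alpha$.
\item If $w$ is $\delta$-close to $C(x)$, it outputs $x_i$ or $\bot$ with probability at least $\beta$.
\end{enumerate}
The code is a \emph{$(q,\delta)$-LDC} if some such algorithm outputs $x_i$ with probability greater than $1/2$ whenever $w$ is $\delta$-close to $C(x)$.
\end{definition}
An LDC is injective, and so is an RLDC with $\alpha+\beta>1$. In both cases $k\le n\ell$.

\subsection{Spreadness and the Capped Estimator}
A \emph{sub-distribution} $\mu$ assigns nonnegative weights to subsets of $[n]$, with total mass $\|\mu\|_1\le1$. We write $\mu\langle T\rangle=\sum_{S\supseteq T}\mu(S)$. For $r>1$, we call $\mu$ \emph{$(m,r)$-spread} if $\mu\langle T\rangle\le m/r^{|T|}$ for every nonempty $T$. For $H\subseteq[n]$, the \emph{puncturing} $\mu^{\circ H}$ is obtained by moving the weight of each set $S$ to $S\setminus H$.

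\begin{definition}[\cite{GGS26b}]
For $W\subseteq[n]$, the \emph{capped Horvitz--Thompson estimator} $\overline R_{\mu,p,\Gamma}(W)$ is the maximum of $\sum_{S\subseteq W}w_S$ subject to $0\le w_S\le\mu(S)p^{-|S|}$ for all $S\subseteq W$, and $\sum_{S\ni u}w_S\le\Gamma$ for all $u\in[n]$.
\end{definition}
The estimator is monotone in $\mu$, and it depends only on the weights of subsets of $W$. For a $p$-random $W$, its mean is at most $\|\mu\|_1$.

\begin{theorem}[{\cite[Sections 4.4 and 4.5]{GGS26b}}]\label{thm:cht}
Let $\mu$ be a sub-distribution supported on sets of size at most $q$. Let $W$ be $p$-random, and let $Z=\overline R_{\mu,p,\Gamma}(W)$.
\begin{enumerate}
\item Let $\theta\in(0,1)$ and $\gamma>0$. If $\E[Z]\le\theta-\gamma$, then $\Pr[Z\ge\theta]\le\exp(-\gamma^2/(2q\Gamma))$. If $\E[Z]\ge\theta+\gamma$, then $\Pr[Z\le\theta]\le\exp(-\gamma^2/(2q\Gamma))$.
\item If $\mu$ is $(m,r)$-spread, $\Gamma=2m/(pr)$, and $pr\ge2(q-1)$, then $\E[Z]\ge\|\mu\|_1-O(q^2/(pr))$.
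\end{enumerate}
\end{theorem}

\section{The Construction}
In this section we prove the upper bounds.

\begin{theorem}\label{thm:upper}
Fix $q,\alpha,\beta,\lambda$ as in Theorem~\ref{thm:general}, and let $L=\max\{q-1,\lceil\lambda(q-2)\rceil-1\}$. There is $\delta>0$ such that for every $0<\varepsilon<1$ and all large $k$, there is a linear $(q,\delta,\alpha,\beta)$-RLDC with a non-adaptive decoder, $\ell=(\log k)^{O(1/\varepsilon)}$, and $n\le k^{1+1/L+\varepsilon}$. If $L=q-1$, one can take $\delta=(1-\beta)/2$, and the decoder has perfect completeness.
\end{theorem}

\subsection{The Code}
Let
\[
h=\lceil(\log k)^{3/\varepsilon}\rceil,\qquad b=\left\lceil\frac{\log k}{L\log h}\right\rceil,\qquad m=Lb,\qquad \Delta=m(h-1)\;.
\]
Then $k\le h^m\le kh^L$ and $m=o(\log k)$. Let $\F$ be a field of characteristic $2$ with $h\log k\le|\F|<2h\log k$, and let $\eta=\Delta/(|\F|-1)$. Then $\eta\le m/\log k=o(1)$.

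Fix $A\subseteq\F$ of size $h$, and identify $[k]$ with a subset of $A^m$. Write $\F^m=U_1\oplus\dots\oplus U_L$, where each $U_j$ is spanned by $b$ coordinate vectors.

\begin{construction}
For $x\in\{0,1\}^k$, let $P_x$ be the polynomial in $m$ variables, of individual degree less than $h$, that equals $x_i$ at each $i\in[k]$ and vanishes on the rest of $A^m$. The positions of the code are the triples $u=(j,z,v)$ with $j\in[L]$, $z\in\F^m$ and $v\in U_j$. The symbol $C(x)_u$ is the list of the $\Delta+1$ coefficients of the univariate polynomial $P_x(z+tv)$.
\end{construction}

The code is linear, and $\ell=(\Delta+1)\log|\F|=(\log k)^{O(1/\varepsilon)}$. Since $|\F|\le2h^{1+\varepsilon/3}$, its length is
\[
n=L|\F|^{m+b}\le L\,4^m\,(kh^L)^{(1+\varepsilon/3)(1+1/L)}\le k^{1+1/L+2\varepsilon/3+o(1)}\;.
\]
We read every symbol $w_u$ of a received word as a univariate polynomial of degree at most $\Delta$.

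\subsection{The Walk}
Given $i\in[k]$, let $z_1=i$. For $j=1,\dots,L$, choose $v_j\in U_j$ and $t_j\in\F\setminus\{0\}$ uniformly and independently, and set
\[ u_j=(j,z_j,v_j),\qquad z_{j+1}=z_j+t_jv_j\;. \]
Finally, let $u_{L+1}=(J,z_{L+1},v)$ for a uniform $J\in[L]$ and a uniform $v\in U_J$. For $j\in[L]$, \emph{test $j$} checks that
\[ w_{u_j}(t_j)=w_{u_{j+1}}(0)\;. \]
If $w=C(x)$, both sides equal $P_x(z_{j+1})$, and $w_{u_1}(0)=x_i$.

\begin{lemma}\label{lem:walk}
Let $w$ be $\delta$-close to $c=C(x)$. The probability that $w_{u_1}\ne c_{u_1}$ and all $L$ tests pass is at most $\delta+L\eta$.
\end{lemma}
\begin{proof}
The vectors $t_jv_j$ are independent and uniform in the subspaces $U_j$, so $z_{L+1}$ is uniform in $\F^m$. Hence $u_{L+1}$ is a uniform position, and $w_{u_{L+1}}\ne c_{u_{L+1}}$ with probability at most $\delta$.

Call $j\in[L]$ \emph{unlucky} if $w_{u_j}\ne c_{u_j}$ but $w_{u_j}(t_j)=c_{u_j}(t_j)$. The parameter $t_j$ is independent of $u_j$, and distinct polynomials of degree at most $\Delta$ agree on at most $\Delta$ points. So each $j$ is unlucky with probability at most $\eta$.

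Suppose that no index is unlucky, that $w_{u_{L+1}}=c_{u_{L+1}}$, and that $w_{u_1}\ne c_{u_1}$. Let $j\le L$ be the largest index with $w_{u_j}\ne c_{u_j}$. Then
\[ w_{u_j}(t_j)\ne c_{u_j}(t_j)=P_x(z_{j+1})=w_{u_{j+1}}(0)\;, \]
so test $j$ fails.
\end{proof}

\subsection{The Decoder}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The decoder samples the walk and, independently, a set $T\subseteq[L]$ of tests. It reads $w_{u_1}$ and the symbols needed for the tests in $T$. If these tests pass and $w_{u_1}(0)\in\{0,1\}$, it outputs $w_{u_1}(0)$. Otherwise it outputs $\bot$. On a codeword it always outputs $x_i$, and it can output a wrong bit only if $w_{u_1}\ne c_{u_1}$.

\paragraph{The case $L=q-1$.}
Take $T=[L]$, which uses $L+1=q$ queries. By Lemma~\ref{lem:walk}, a wrong bit is output with probability at most $\delta+L\eta$. For $\delta=(1-\beta)/2$ and large $k$, this is at most $1-\beta$.

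\paragraph{The case $L>q-1$.}
Here $L<\lambda(q-2)$. With probability $1-\alpha$ the decoder outputs $\bot$ at once. Otherwise it takes $T$ to be a uniform cyclic interval of $q-2$ elements of $[L]$.

If $T$ does not wrap around, its tests use $q-1$ symbols, and $u_1$ adds at most one more. If $T$ wraps around, it consists of two intervals. Their tests use at most $q$ symbols, including $u_1$.

Each fixed test lies in $T$ with probability $(q-2)/L$. By Lemma~\ref{lem:walk}, a wrong bit is therefore output with probability at most
\[ \alpha\left(1-\frac{q-2}L+\delta+L\eta\right)\;. \]
Since $(q-2)/L>1/\lambda$ and $\alpha(1-1/\lambda)=1-\beta$, this is at most $1-\beta$ for a small constant $\delta$ and large $k$.
\end{proof}

\begin{remark}
The same code is relaxed locally \emph{correctable} with $L+2$ queries. To correct position $u_0=(j,z,v)$, choose a uniform $t_0\ne0$, start the walk at $z_1=z+t_0v$, and add the test $w_{u_0}(t_0)=w_{u_1}(0)$. Output $w_{u_0}$ if all tests pass. The proof of Lemma~\ref{lem:walk} bounds the probability of a wrong output by $\delta+(L+1)\eta$.
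\end{remark}

\section{The Lower Bound for Relaxed Codes}
In this section we prove the following.

\begin{theorem}\label{thm:lower}
Fix $q\ge2$, $\delta>0$, and $\alpha,\beta$ with $\alpha+\beta>1$. Let $\lambda=\frac\alpha{\alpha+\beta-1}$ and $d=\lfloor\lambda q\rfloor$. Every $(q,\delta,\alpha,\beta)$-RLDC with $\ell$-bit symbols satisfies
\[ n=\Omega\left(\left(\frac k{\ell(\ell+\log k)}\right)^{\frac d{d-1}}\right)\;. \]
\end{theorem}

\subsection{Sharp Spreadness Extraction}
The next lemma loses a $q/(d+1)$ fraction of the mass, where the lemma of~\cite{GGS26a} loses $q/d$. The count in its proof is a version of the cycle lemma~\cite{DM47}.

\begin{lemma}\label{lem:extract}
Let $\nu$ be a sub-distribution supported on sets of size at most $q$. Let $d\ge q$ be an integer and let $r>1$. There are $j\in\{0,\dots,d\}$, a set $H$ with $|H|\le qr^j$, and an $(r^{-j},r)$-spread sub-distribution $\sigma\le\nu^{\circ H}$ such that
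\[ \|\sigma\|_1\ge\left(1-\frac q{d+1}\right)\|\nu\|_1\;. \]
\end{lemma}
\begin{proof}
For $0\le j\le d$, let $H_j=\{u:\nu\langle\{u\}\rangle>r^{-j}\}$, and let $H_{d+1}=[n]$. These sets are nested and $H_0=\emptyset$. Since $\sum_u\nu\langle\{u\}\rangle\le q$, we have $|H_j|\le qr^j$ for $j\le d$.

For a set $S$, let $f_S(j)=j-|S\cap H_j|$. Call $j\le d$ a \emph{cut} of $S$ if $f_S(j')>f_S(j)$ for all $j<j'\le d+1$. Equivalently,
\begin{equation}\label{eq:cut}
|S\cap(H_{j'}\setminus H_j)|<j'-j\qquad\text{for all }j<j'\le d+1\;.
\end{equation}

\paragraph{Counting cuts.}
We have $f_S(0)=0$ and $f_S(d+1)=d+1-|S|$, and $f_S$ rises by at most $1$ in each step. For an integer $0\le a\le d-|S|$, let $j$ be the last index with $f_S(j)\le a$. Then $j\le d$, $f_S(j)=a$, and $j$ is a cut of $S$. So every set in the support of $\nu$ has at least $d+1-q$ cuts.

By averaging, some $j$ is a cut of a family $\mathcal D$ of sets that carries at least a $1-q/(d+1)$ fraction of the mass of $\nu$. Let $H=H_j$. Let $\sigma$ be the restriction of $\nu$ to $\mathcal D$, punctured by $H$.

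\paragraph{Spreadness.}
Let $T$ be nonempty with $\sigma\langle T\rangle>0$. Then $T\subseteq S\setminus H_j$ for some $S\in\mathcal D$. Taking $j'=d+1$ in~\eqref{eq:cut} gives $j+|T|\le d$. Taking $j'=j+|T|$ then shows that some $u\in T$ lies outside $H_{j+|T|}$. Hence
\[ \sigma\langle T\rangle\le\nu\langle\{u\}\rangle\le r^{-j}/r^{|T|}\;.\qedhere \]
\end{proof}

\subsection{Decoding from a Sample}
We follow the decoder of~\cite{GGS26b}. Since $\lambda\ge1$ we have $d\ge q$. Since $d+1>\lambda q$, the constant
\[ \gamma=\frac14\left(\alpha\Bigl(1-\frac q{d+1}\Bigr)-(1-\beta)\right) \]
is positive. Let $\theta=1-\beta+2\gamma$, which lies in $(0,1)$. For a sufficiently large constant $D$, set
\[
r=(\delta n/q)^{1/d},\qquad p=\frac{D(\ell+\log n+1)}r,\qquad \Gamma_j=\frac{2r^{-j}}{pr}\;.
\]

\begin{lemma}\label{lem:sample}
Suppose that $p<1$, and let $W$ be $p$-random. There is a function of $(i,W,C(x)|_W)$ that equals $x_i$ with probability at least $2/3$, for every $x$ and $i$.
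\end{lemma}
\begin{proof}
Note that $p<1$ implies $r>1$. Fix $i$, and let $c=C(x)$. A \emph{guess} is a triple $(j,H,\kappa)$ with $0\le j\le d$, $|H|\le qr^j$, and $\kappa\in\Sigma^H$. It defines the word $y$ obtained from $c$ by writing $\kappa$ on $H$. Since $|H|\le qr^d=\delta n$, the word $y$ is $\delta$-close to $c$.

For a guess and a bit $b$, let $\rho(S)$ be the probability that the relaxed decoder outputs $b$ on $y$ and that $S$ is exactly the set of positions it queries outside $H$. Let $Z=\overline R_{\rho,p,\Gamma_j}(W)$. For $S\subseteq W$, the weight $\rho(S)$ is determined by $\kappa$ and $c|_W$. So $Z$ can be computed from the sample. We go over all guesses and bits in a fixed order, and output the first bit with $Z\ge\theta$. If there is none, we output $0$.

\paragraph{Soundness.}
Let $b=1-x_i$. Then $\E[Z]\le\|\rho\|_1\le1-\beta\le\theta-\gamma$. By Theorem~\ref{thm:cht},
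\[ \Pr[Z\ge\theta]\le\exp\left(-\frac{\gamma^2\,pr\cdot r^j}{4q}\right)\;. \]
For each $j$ there are at most $(1+n2^\ell)^{qr^j}\le\exp(qr^j(\ell+\log n+1))$ guesses. So the probability that some guess reaches the threshold with the wrong bit is at most
\[
\sum_{j=0}^d\exp\left(-r^j(\ell+\log n+1)\Bigl(\frac{\gamma^2D}{4q}-q\Bigr)\right)\le\frac16\;.
\]

\paragraph{Completeness.}
Let $\nu(S)$ be the probability that the relaxed decoder, run on $c$, queries exactly $S$ and outputs $x_i$. Then $\|\nu\|_1\ge\alpha$. Lemma~\ref{lem:extract} gives $j$, $H$ and $\sigma$ with
\[ \|\sigma\|_1\ge\alpha\Bigl(1-\frac q{d+1}\Bigr)=\theta+2\gamma\;. \]
For the guess $(j,H,c|_H)$ and the bit $b=x_i$, we have $\rho=\nu^{\circ H}\ge\sigma$. Since $pr\ge D$, monotonicity and the second part of Theorem~\ref{thm:cht} give $\E[Z]\ge\theta+\gamma$. The first part then gives $\Pr[Z<\theta]\le\exp(-\gamma^2D/(4q))\le1/6$.

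If neither failure occurs, the output is $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We claim that $k=O(pn\ell)$. If $p\ge1$, this follows from $k\le n\ell$. Otherwise, let $X$ be a uniform message. By Lemma~\ref{lem:sample} and Fano's inequality, the entropy of $X$ given $(W,C(X)|_W)$ is at most $h_2(1/3)k$, where $h_2$ is the binary entropy function. This conditional entropy is also at least $k-pn\ell$, because $W$ is independent of $X$ and the sample has $pn\ell$ bits on average. The claim follows.

Therefore $k=O(\ell(\ell+\log n)\,n^{1-1/d})$. As $d\ge2$, the theorem is trivial when $n>k^2$. Otherwise $\log n\le2\log k$, and rearranging gives the bound.
\end{proof}

\section{The Lower Bound for Linear LDCs}
We first prove Lemma~\ref{lem:graph}, and then reduce the $q$-query case to it.

\subsection{Closures of Random Samples}
Fix $t\ge1$, and let $V$ be a vector space over $\F_2$ of dimension at most $\ell$. The functions $V\to\F_2$ of degree at most $t$ form a space of dimension at most $N:=(\ell+1)^t$. For $X\subseteq V$, let $\cl(X)$ be the set of common zeros of all such functions that vanish on $X$.

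\begin{claim}\label{claim:closure}
Let $a_1,\dots,a_M\in V$, not necessarily distinct. Select each index independently with probability $\rho$, and let $X$ be the set of selected points. The expected number of indices $j$ with $a_j\notin\cl(X)$ is at most $N/\rho$.
\end{claim}
\begin{proof}
Let $\phi_j$ be the functional that evaluates a function of degree at most $t$ at $a_j$. Let $B_j$ be the event that $\phi_j$ is not spanned by the selected $\phi_{j'}$ with $j'\ne j$. If $a_j\notin\cl(X)$, then $B_j$ occurs.

The functionals $\phi_j$ for which $j$ is selected and $B_j$ occurs are linearly independent, so there are at most $N$ of them. The event $B_j$ is independent of whether $j$ is selected. Taking expectations gives $\rho\sum_j\Pr[B_j]\le N$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:graph}}
Let $g=\lceil5t(\ell+1)n^{1/t}\rceil$. Then
\begin{equation}\label{eq:g}
5t\le g\le6t(\ell+1)n^{1/t}\qquad\text{and}\qquad\binom gt\ge(g/t)^t>2nN\;.
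\end{equation}
Suppose that the edge set $E$ violates the lemma. Then $|E|>4tnNg$.

For each edge $f=\{u,v\}$ of color $i$, fix $a_{f,u}\in V_u$ and $a_{f,v}\in V_v$ with $a_{f,u}+a_{f,v}=e_i$. Choose a uniformly random map $\chi\colon I\to[g]$, and call $\chi(i)$ the \emph{class} of the edges of color $i$. The vectors $e_i$ are independent, so there is a linear map $\pi$ into $\F_2^g$ that sends each $e_i$ to the standard basis vector $\mathbf b_{\chi(i)}$.

Let $\mathcal P$ be the space of multilinear polynomials of degree at most $t$ on $\F_2^g$. Let $\mathcal I\subseteq\mathcal P$ consist of those that vanish on $\pi(V_u)$ for every $u$. Each $u$ imposes at most $N$ linear conditions, so $\mathcal I$ has codimension at most $nN$ in $\mathcal P$, for every choice of $\chi$.

\begin{claim}\label{claim:monomial}
Fix distinct $j_1,\dots,j_t\in[g]$. With probability at least $1/2$ over $\chi$, no polynomial in $\mathcal I$ contains the monomial $z_{j_1}\cdots z_{j_t}$.
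\end{claim}

Before proving the claim, we show that it implies the lemma. By averaging, for some $\chi$ at least $\frac12\binom gt$ monomials appear in no polynomial of $\mathcal I$. Then the codimension of $\mathcal I$ is at least $\frac12\binom gt$, which exceeds $nN$ by~\eqref{eq:g}. This is a contradiction.

\begin{proof}[Proof of Claim~\ref{claim:monomial}]
We define edge sets $E=E_0\supseteq E_1\supseteq\dots\supseteq E_t$. Given $E_{s-1}$, let
\[
X_{s,u}=\{a_{f,u}\;:\;f\in E_{s-1},\ u\in f,\ f\text{ has class }j_s\}\subseteq V_u\;.
\]
Let $E_s$ consist of the edges $f\in E_{s-1}$ that do not have class $j_s$ and satisfy $a_{f,u}\in\cl(X_{s,u})$ at both endpoints $u$. Closures are taken inside $V_u$, and do not involve $\pi$.

\paragraph{Some edge survives.}
Condition on the sets $\chi^{-1}(j_1),\dots,\chi^{-1}(j_{s-1})$. They determine $E_{s-1}$, and no edge of $E_{s-1}$ has a color in them. Every other color receives class $j_s$ independently, with probability
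\[ \rho=\frac1{g-s+1}\in\left[\frac1g,\frac1{4t}\right]\;. \]
The edges at a vertex have distinct colors, so Claim~\ref{claim:closure} applies at each vertex. Hence
\[ \E\bigl[|E_{s-1}\setminus E_s|\bigr]\le\frac{|E|}{4t}+nNg\;. \]
Summing over $s$ gives $\E[|E\setminus E_t|]\le|E|/4+tnNg\le|E|/2$. By Markov's inequality, $E_t\ne\emptyset$ with probability at least $1/2$.

\paragraph{Differentiating along the surviving edges.}
Say that a polynomial \emph{vanishes on} an edge $f=\{u,v\}$ if it is zero at both $\pi(a_{f,u})$ and $\pi(a_{f,v})$. Write $\partial_jP(z)=P(z)+P(z+\mathbf b_j)$. We show that if $P\in\mathcal P$ vanishes on every edge of $E_{s-1}$, then $\partial_{j_s}P$ vanishes on every edge of $E_s$.

Let $f\in E_{s-1}$ have class $j_s$. Its two points differ by $\mathbf b_{j_s}$, and $P$ is zero at both. So $\partial_{j_s}P$ is zero at both. Thus, for every $u$, the function $(\partial_{j_s}P)\circ\pi$ vanishes on $X_{s,u}$. It has degree at most $t$ on $V_u$, so it vanishes on $\cl(X_{s,u})$. By the definition of $E_s$, this proves the statement.

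Now let $P\in\mathcal I$. It vanishes on every edge of $E_0$, so by induction $\partial_{j_t}\cdots\partial_{j_1}P$ vanishes on every edge of $E_t$. Since $P$ has degree at most $t$, this derivative is a constant, equal to the coefficient of $z_{j_1}\cdots z_{j_t}$ in $P$. If $E_t\ne\emptyset$, the constant is zero.
\end{proof}

\subsection{From $q$ Queries to a Graph}
\begin{theorem}\label{thm:ldc-full}
Let $q\ge2$, and let $C\colon\{0,1\}^k\to\Sigma^n$ be a linear $(q,\delta)$-LDC with $\ell$-bit symbols. For every integer $t\ge1$,
\[
k^{q-1}\le\frac{768\,q}\delta\,t^2\,(8\ell)^{q-2}(\ell+1)^{t+1}\,n^{q-2+1/t}\;.
\]
\end{theorem}
\begin{proof}
Each bit of the symbol $C(x)_u$ is a linear form in $x$. Let $V_u\subseteq\F_2^k$ be the span of these $\ell$ forms, and let $e_1,\dots,e_k$ be the standard basis. A set $Q\subseteq[n]$ of size at most $q$ is a \emph{decoding set} for $i$ if $e_i\in\sum_{u\in Q}V_u$.

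\paragraph{Disjoint decoding sets.}
As in~\cite{KT00,GKST06}, each $i$ has a family $M_i$ of at least $\delta n/q$ disjoint decoding sets. Otherwise, the union $T$ of a maximal disjoint family has size less than $\delta n$ and meets every decoding set. Choose $x$ uniformly, and replace the symbols of $C(x)$ on $T$ by zero. Fix the decoder's randomness. Each transcript only fixes the symbols on a set that avoids $T$, which is not a decoding set. So $x_i$ is uniform given the transcript, and the decoder succeeds with probability at most $1/2$. This contradicts the definition of an LDC.

Add $n$ dummy positions with zero subspaces, and pad every singleton $\{u\}\in M_i$ with the dummy of $u$. Then mark two elements in each set of each $M_i$.

\paragraph{Shortening.}
Let $p=k/(8n\ell)<1$ and $\mu=(\delta n/q)\,p^{q-2}$. We show that
\begin{equation}\label{eq:mu}
k\mu\le768\,t^2(\ell+1)^{t+1}n^{1+1/t}\;,
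\end{equation}
which is the theorem after substituting $p$. If $\mu<64$, then $k\mu<64n\ell$ and~\eqref{eq:mu} holds. So assume $\mu\ge64$.

Let $S\subseteq[n]$ be $p$-random. A set of $M_i$ \emph{survives} if all its unmarked elements lie in $S$. The number $Y_i$ of survivors in $M_i$ is a sum of independent indicators, with mean at least $\mu$. By Chebyshev's inequality, $\Pr[Y_i<\mu/2]\le4/\mu\le1/16$. Applying Markov's inequality twice, we find a choice of $S$ such that $|S|\le4pn$, and $Y_i\ge\mu/2$ for all but at most $k/4$ indices $i$.

The subspace $U=\sum_{u\in S}V_u$ has dimension at most $4pn\ell=k/2$. So at least $k/2$ of the vectors $e_i$ are linearly independent modulo $U$. Among them, choose a set $I$ of at least $k/4$ indices with $Y_i\ge\mu/2$.

\paragraph{The graph.}
For each $i\in I$ and each survivor in $M_i$, join its two marked elements by an edge of color $i$. This gives a loopless multigraph on $2n$ vertices with at least $k\mu/8$ edges, and every color class is a matching. In the quotient $\F_2^k/U$, every edge $\{u,v\}$ of color $i$ satisfies $e_i\in V_u+V_v$. By Lemma~\ref{lem:graph},
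\[ k\mu/8\le24\,t^2(\ell+1)^{t+1}(2n)^{1+1/t}\;, \]
which implies~\eqref{eq:mu}.
\end{proof}

\section{Completing the Proofs}
\begin{proof}[Proof of Theorems~\ref{thm:exact} and~\ref{thm:general}]
Theorem~\ref{thm:general} is the combination of Theorems~\ref{thm:upper} and~\ref{thm:lower}. For Theorem~\ref{thm:exact}, take $\alpha=\beta=1-s$, so that $\lambda=\frac{1-s}{1-2s}$. The condition $s<1/(q+2)$ is equivalent to $\lambda q<q+1$. Hence $d=q$ in Theorem~\ref{thm:lower}, and $L=q-1$ in Theorem~\ref{thm:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldc}]
If $\ell=k^{o(1)}$, then Theorem~\ref{thm:ldc-full} gives $k^{q-1-o(1)}\le n^{q-2+1/t}$ for every constant $t$. Letting $t$ grow proves both statements.
\end{proof}

\begin{thebibliography}{BGHSV06}
\bibitem[AGKM23]{AGKM23} O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. STOC 2023.
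\bibitem[AS21]{AS21} V.~R. Asadi and I.~Shinkar. Relaxed locally correctable codes with improved parameters. ICALP 2021.
\bibitem[BBC+23]{BBC23} A.~R. Block, J.~Blocki, K.~Cheng, E.~Grigorescu, X.~Li, Y.~Zheng, and M.~Zhu. On relaxed locally decodable codes for Hamming and insertion-deletion errors. CCC 2023. See also arXiv:2602.20278.
\bibitem[BGHSV06]{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J. Comput., 2006.
\bibitem[BHKL25]{BHKL25} A.~Basu, J.-T. Hsieh, P.~K. Kothari, and A.~D. Lin. Improved lower bounds for all odd-query locally decodable codes. FOCS 2025.
\bibitem[CGS22]{CGS22} A.~Chiesa, T.~Gur, and I.~Shinkar. Relaxed locally correctable codes with nearly-linear block length and constant query complexity. SIAM J. Comput., 2022.
\bibitem[CLM26]{CLM26} K.~Cheng, X.~Li, and S.~Mao. When relaxation does not help: RLDCs with small soundness yield LDCs. arXiv:2603.03717, 2026.
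\bibitem[DGL23]{DGL23} M.~Dall'Agnol, T.~Gur, and O.~Lachish. A structural theorem for local algorithms with applications to coding, testing, and verification. SIAM J. Comput., 2023.
\bibitem[DJK+02]{DJKLR02} A.~Deshpande, R.~Jain, T.~Kavitha, S.~V. Lokam, and J.~Radhakrishnan. Better lower bounds for locally decodable codes. CCC 2002.
\bibitem[DM47]{DM47} A.~Dvoretzky and T.~Motzkin. A problem of arrangements. Duke Math. J., 1947.
\bibitem[DS07]{DS07} Z.~Dvir and A.~Shpilka. Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. SIAM J. Comput., 2007.
\bibitem[GGS26a]{GGS26a} G.~Goldberg, T.~Gur, and S.~Saraogi. Nearly tight lower bounds for relaxed locally decodable codes via robust daisies. 2026.
\bibitem[GGS26b]{GGS26b} G.~Goldberg, T.~Gur, and S.~Saraogi. Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz--Thompson estimator. arXiv:2611.04678, 2026.
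\bibitem[GKMM25]{GKMM25} E.~Grigorescu, V.~M. Kumar, P.~Manohar, and G.~Mon. Relaxed vs.\ full local decodability with few queries: Equivalence and separations for linear codes. arXiv:2511.02633, 2025.
\bibitem[GKST06]{GKST06} O.~Goldreich, H.~Karloff, L.~J. Schulman, and L.~Trevisan. Lower bounds for linear locally decodable codes and private information retrieval. Comput. Complexity, 2006.
\bibitem[GL21]{GL21} T.~Gur and O.~Lachish. On the power of relaxed local decoding algorithms. SIAM J. Comput., 2021.
\bibitem[GMWZ25]{GMWZ25} T.~Gur, D.~Minzer, G.~Weissenberg, and K.~Z. Zheng. 3-query RLDCs are strictly stronger than 3-query LDCs. arXiv:2512.12960, 2025.
\bibitem[JM25]{JM25} O.~Janzer and P.~Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. FOCS 2025.
\bibitem[KdW04]{KdW04} I.~Kerenidis and R.~de~Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. J. Comput. Syst. Sci., 2004.
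\bibitem[KT00]{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. STOC 2000.
\bibitem[NW15]{NW15} Z.~Nie and A.~Y. Wang. Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry. J. Combin. Theory Ser. A, 2015.
\bibitem[RS96]{RS96} R.~Rubinfeld and M.~Sudan. Robust characterizations of polynomials with applications to program testing. SIAM J. Comput., 1996.
\bibitem[WdW05]{WdW05} S.~Wehner and R.~de~Wolf. Improved lower bounds for locally decodable codes and private information retrieval. ICALP 2005.
\bibitem[Woo07]{Woo07} D.~P. Woodruff. New lower bounds for general locally decodable codes. ECCC TR07-006, 2007.
\bibitem[Woo12]{Woo12} D.~P. Woodruff. A quadratic lower bound for three-query linear locally decodable codes over any field. J. Comput. Sci. Technol., 2012.
\end{thebibliography}
\end{document}
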